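\documentclass[11pt,oneside]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Random Bergman metrics and the Mabuchi action]{Sharp asymptotics for random Bergman metrics and convergence towards the Mabuchi action}
\author{Claude}
\date{Autonomous unpublished manuscript}

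\begin{abstract}
We study a canonical measure on the symmetric space of Bergman metrics of a polarized manifold $(X,L)$. Its density with respect to Haar measure is a power of a Toeplitz determinant, and it involves no background metric. When $c_1(L)$ contains a metric of constant scalar curvature and $\Aut(X,L)$ is finite, we find the exact critical value of the coupling constant. Above this value we prove a large deviation principle whose rate function is Mabuchi's K-energy. This carries out a program of Ferrari, Klevtsov and Zelditch, in every dimension. Conversely, the random metrics converge only if a unique constant scalar curvature metric exists. For larger couplings we also obtain a strong Szeg\"o type theorem: the fluctuations converge to the Gaussian field of the Lichnerowicz operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{B} Berman studied the free fermions attached to high powers of a line bundle over a Riemann surface of constant curvature. He bounded their Toeplitz determinants by a determinantal Moser--Trudinger inequality and deduced a strong Szeg\"o theorem. The metric there is given in advance. Here we make it random, and weight each metric by its Toeplitz determinant. The result is a regularized integral over K\"ahler metrics, of the kind proposed by Ferrari, Klevtsov and Zelditch \cite{FKZ,KZ}. We determine when it converges, prove a Large Deviation Principle (LDP) for it, and show that the constant scalar curvature K\"ahler (cscK) metric emerges in the limit. The main step is to dominate the integrand by a mixture of Wishart laws, using a representation by determinantal point processes.

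\subsection{The general setup}

Let $L$ be an ample line bundle over a connected compact complex manifold $X$ of dimension $n$. Fix a metric $\|\cdot\|$ on $L$ whose normalized curvature $\omega$ is a K\"ahler form, and put $N=N_k=\dim H^0(X,kL)$. A Hermitian product $H$ on $H^0(X,kL)$, with orthonormal basis $(s_j)$, determines
\[
F_H:=\frac1N\sum_{j=1}^N\|s_j\|^2,\qquad \phi_H:=\frac1k\log F_H ,
\]
and hence the \emph{Bergman metric} $\omega+dd^c\phi_H$. The Hermitian products, modulo scaling, form the symmetric space $\cB_k=SL(N,\mathbb C)/SU(N)$. We write $dH$ for its Haar measure.

The proposal of \cite{FKZ} is to define path integrals over K\"ahler metrics as limits of Gibbs measures
\begin{equation}\label{gibbs}
\frac1{Z_k(\gamma)}\,e^{-\gamma S_k(H)}dH ,
\end{equation}
where $S_k$ is a geometric action and $\gamma>0$ is a coupling constant. The action of the limiting theory is defined there as the rate function of an LDP. Since $dH$ grows exponentially at infinity, two problems arise \cite{KZ}: to find the critical coupling above which $Z_k(\gamma)$ is finite, and to establish the LDP.

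\subsection{The canonical setting}

Let $N'=\dim H^0(X,kL+K_X)$. The elements of this space are $kL$-valued $n$-forms, so a metric on $kL$ gives it an $L^2$-product with no choice of volume form. Write $T_k'[w]$ for the Toeplitz operator with symbol $w$ on this Hilbert space. Heine's formula reads
\begin{equation}\label{heine}
\det T_k'[w]=\E\big(w(x_1)\cdots w(x_{N'})\big),
\end{equation}
where the expectation refers to the \emph{adjoint determinantal point process} of \cite{B}. We take as action
\begin{equation}\label{action}
\cD_k(H):=\frac1N\log\det H-\frac1{N'}\log\det T_k'[1/F_H].
\end{equation}
It is invariant under scaling of $H$. The matrix $T'_k[1/F_H]$ is the Gram matrix for the Fubini--Study metric of $H$, so a change of reference metric or of bases only adds a constant to $\cD_k$. Thus the measure \eqref{gibbs} with $S_k=\cD_k$ depends only on $(X,kL)$ and $\gamma$. We call it the law of the \emph{canonical random Bergman metric}. For $\gamma=pN'$ its density on $\{\det H=1\}$ is the partition function of $p$ species of free fermions.

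\subsection{Statement of the main results}

Let $\Aut(X,L)$ be the group of automorphisms of $X$ which lift to $L$. We will refer to the following condition:
\begin{equation}\tag{$\star$}
c_1(L)\text{ contains a cscK metric and }\Aut(X,L)\text{ is finite.}
\end{equation}
The cscK metric is then unique \cite{D1}. Every polarized Riemann surface of positive genus satisfies $(\star)$.

\begin{thm}[critical coupling]\label{thm:crit}
Let $k$ be large. Then $Z_k(\gamma)=\infty$ for $\gamma\le N(N-1)$. If $(\star)$ holds, then $Z_k(\gamma)<\infty$ for every $\gamma>N(N-1)$.
\end{thm}

Let $\cX$ be the space of $\omega$-psh functions of finite energy with supremum zero, with its strong topology. It is the $L^1$-Mabuchi completion of the space of K\"ahler metrics in $c_1(L)$. We view $\phi_H$ as a point of $\cX$ by subtracting its supremum. Denote the K-energy by $\cM$ (see Section \ref{sub:not}).

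\begin{thm}[LDP]\label{thm:ldp}
Assume $(\star)$ and $\liminf\gamma_k/N_k^2>1$. Then the canonical random Bergman metrics with coupling $\gamma_k$ satisfy an LDP on $\cX$, at speed $\gamma_k$ and with good rate function $\cM-\inf\cM$. Moreover,
\[
\frac1{\gamma_k}\log\frac{Z_k(\gamma_k)}{c_N(\gamma_k)}\longrightarrow-\inf\cM ,
\]
where $c_N$ is the product of Gamma functions in \eqref{cN}.
\end{thm}

By Theorem \ref{thm:crit} the constant $1$ in the hypothesis cannot be lowered. When $\gamma_k$ is of order $N^2$ it is comparable to $\dim\cB_k$, so the Haar measure competes with the action and Laplace's method does not apply. The theorem shows that the rate function is nevertheless the K-energy, with no correction.

Condition $(\star)$ is also necessary. Below, $J$ is the usual exhaustion function on $\cX$.

\begin{thm}\label{thm:equiv}
Let $(X,L)$ be any polarized manifold and assume $\liminf\gamma_k/N_k^2>1$. The following are equivalent.
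\begin{enumerate}
\item Condition $(\star)$ holds.
\item $Z_k(\gamma_k)<\infty$ for large $k$, and the random metrics converge in probability to a point of $\cX$.
\item There is $A>0$ such that, for infinitely many $k$, $Z_k(\gamma_k)<\infty$ and $\mathrm{Prob}\{J(\phi_H)\le A\}\ge1/A$.
\end{enumerate}
The limit in (2) is the cscK metric.
\end{thm}

Finally we describe the fluctuations. Under $(\star)$, let $\psi_*$ be the potential of the cscK metric and $\mu_*$ its normalized volume form. Let $\mathbb L$ be its Lichnerowicz operator, i.e.\ minus the linearization of the scalar curvature. It is self-adjoint, elliptic of order four, and positive on functions of mean zero.

\begin{thm}[strong Szeg\"o type theorem]\label{thm:szego}
Assume $(\star)$. For large $k$ the action $\cD_k$ has a unique minimizer $H_k\in\cB_k$, and $\phi_{H_k}\to\psi_*$ in $C^\infty(X)/\mathbb R$. If $\gamma_k\ge k^{40(n+1)}$, then for every smooth real function $u$ with $\int u\,\mu_*=0$
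\[
\log\E\exp\Big(\sqrt{\gamma_k}\int_X(\phi_H-\phi_{H_k})\,u\,\mu_*\Big)\longrightarrow\frac12\int_Xu\,\mathbb L^{-1}u\;\mu_* .
\]
If $\gamma_k$ grows faster than every power of $k$, the random metrics converge to the cscK metric in $C^\infty$, in probability.
\end{thm}

\begin{cor}[CLT]
Under $(\star)$, and for $\gamma_k\ge k^{40(n+1)}$, the fields $\sqrt{\gamma_k}(\phi_H-\phi_{H_k})$, modulo constants, converge in finite dimensional distributions to the centered Gaussian field with covariance $\mathbb L^{-1}$.
\end{cor}

For $n=2$ this field is logarithmically correlated. Unlike the thresholds in Theorems \ref{thm:crit} and \ref{thm:ldp}, the exponent $40(n+1)$ is surely not optimal.

\subsection{Relations to previous results}

\subsubsection*{Random K\"ahler metrics}
The closest work is that of Klevtsov and Zelditch \cite{KZ}. They introduced the critical coupling and computed it for the $\nu$-balancing energy, which depends on a background volume form $\nu$. In our normalization their value is also $N(N-1)$. They posed the LDP as a main goal of the program and left it open even for that action; we settle that case in Section \ref{sub:nu}. We do not treat Donaldson's balancing energy. Wishart laws centered at a background metric were studied in \cite{FKZ2}. On Riemann surfaces, Lacoin, Rhodes and Vargas \cite{LRV} constructed a Liouville--Mabuchi path integral at fixed coupling, based on the Gaussian free field instead of Haar measure. For $L=K_X$ the K-energy is also the rate function of Berman's canonical point process \cite{B2}.

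\subsubsection*{Quantization of the K-energy}
The second term in \eqref{action} is Berndtsson's functional \cite{Bo}, the adjoint version of a functional of Donaldson \cite{D2}. Its convexity, and the convergence to the K-energy at a fixed smooth metric, come from those papers. An integral over $\cB_k$ requires estimates which hold on all of $\cB_k$. We prove these in Section \ref{sec:action}, using the existence theorem of Chen and Cheng \cite{CC}. The proof of Theorem \ref{thm:szego} adapts Donaldson's approximate solutions \cite{D1}, and the limiting covariance is consistent with Fine's asymptotics for the Hessian of the balancing energy \cite{F}. The idea of dominating a maximized likelihood by a mixture is borrowed from universal coding \cite{BRY}. Replacing a basis by a few Gaussian sections is a device also used by Hisamoto \cite{Hi}, to estimate metric entropy.

\subsection{Notation}\label{sub:not}

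Throughout, $k$ is large and $C,\delta$ denote positive constants independent of $k$. Fix $m$ such that $mL$ is very ample and $mL-K_X$ is base point free. We choose the reference metric so that $\sum\|e_j\|^2=1$ for a basis $(e_j)$ of $H^0(X,mL)$.

\subsubsection{Energy functionals}
Let $\cH$ be the set of smooth $\phi$ with $\omega_\phi:=\omega+dd^c\phi>0$. Put $\MA(\phi)=\omega_\phi^n/L^n$ and $\mu=\MA(0)$. The scalar curvature $R_\phi$ is the $\omega_\phi$-trace of the Ricci form, normalized to lie in $c_1(X)$, and $\bar R$ is its mean. For a K\"ahler form $\theta$, let $\bar\theta$ be the mean of $\tr_\phi\theta$. The functionals $\cE$, $\cE_\theta$ and $\cM$ vanish at $0$ and have differentials
\[
\MA(\phi),\qquad(\tr_\phi\theta)\MA(\phi),\qquad(\bar R-R_\phi)\MA(\phi).
\]
We put
\[
\cJ_\theta=\cE_\theta-\bar\theta\cE,\qquad J(\phi)=\sup\phi-\cE(\phi),\qquad I(\phi,\psi)=\int(\phi-\psi)(\MA(\psi)-\MA(\phi)).
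\]
A functional is \emph{coercive} if it is bounded below by $\delta J-C$. Let $\cE^1$ be the set of $\omega$-psh functions with $\cE>-\infty$. \emph{Strong} convergence in $\cE^1$ means $L^1$-convergence together with convergence of $\cE$. We use the following known facts.

\begin{itemize}
\item[(P1)] On $\omega$-psh functions $\cE$ is increasing and $L^1$-upper semicontinuous, the supremum is $L^1$-continuous, and $\{\sup\phi=0\}$ is $L^1$-compact. Every $\omega$-psh function is a decreasing limit of elements of $\cH$ \cite{GZ}. If $\phi_k\to\phi$ in $L^1$ and $\phi\in\cE^1$, then $e^{-a\phi_k}\to e^{-a\phi}$ in $L^1$ for all $a>0$ \cite{DK,GZ}.
\item[(P2)] The strong topology is defined by a metric $d_1$. One has $d_1(\phi,\psi)=\cE(\phi)-\cE(\psi)$ if $\phi\ge\psi$, and $|\sup\phi|\le C(1+d_1(\phi,0))$ \cite{Da}. The functional $\cE_\theta$ is strongly continuous \cite{BDL1}.
\item[(P3)] $I$ satisfies the triangle inequality up to a constant factor, and $\phi_j\to\phi$ in $\cX$ if and only if $I(\phi_j,\phi)\to0$. The functions $1+I(\cdot,0)$ and $1+J$ are comparable. For $v\in\cH$, the difference $\cJ_{\omega_v}(\phi)-\cJ_{\omega_v}(v)$ lies between $I(\phi,v)/(n+1)$ and $I(\phi,v)$ \cite{BBEGZ}.
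\item[(P4)] $\cM$ extends to a lower semicontinuous function on $\cX$ with $\cM\ge-C(1+J)$, and the sets $\{\cM\le A,\ J\le A\}$ are compact. Each $\phi\in\cX$ is a strong limit of $\psi_j\in\cH$ with $\cM(\psi_j)\to\cM(\phi)$ \cite{BBEGZ,BDL1}.
\item[(P5)] Condition $(\star)$ implies that $\cM$ is coercive \cite{BDL2}. Any minimizer of $\cM$ on $\cX$ is a smooth cscK potential. If $\cM+\cJ_\theta$ is coercive, then $R_\psi-\bar R=\tr_\psi\theta-\bar\theta$ has a solution $\psi\in\cH$ \cite{CC}.
\end{itemize}

\subsubsection{Quantized functionals}
We identify Hermitian products on $H^0(X,kL)$ with positive operators by means of the $L^2(\mu)$-product. Toeplitz operators on this space are written $T_k[w]$. We call $H$ \emph{normalized} if its least eigenvalue $\lambda_{\min}(H)$ is $1$. Put
\[
\cE_k(H)=-\frac{\log\det H}{kN},\qquad J_k(H)=-\cE_k\Big(\frac H{\lambda_{\min}(H)}\Big),\qquad \cL_k(\phi)=-\frac{\log\det T'_k[e^{-k\phi}]}{kN'} .
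\]
Then $\cD_k(H)=k(\cL_k(\phi_H)-\cE_k(H))$. We also need
\[
\cD_k^0(H):=-\frac1N\log\det\big(H^{-1}T_k[1/F_H]\big).
\]
It is nonnegative, because $\tr(H^{-1}T_k[1/F_H])=N$. By Heine's formula and H\"older's inequality, $\log\det T_k[e^f]$ and $\log\det T'_k[e^f]$ are convex in $f$. In particular $\cL_k$ is concave. Its differential $\beta_k(\phi)$ is the normalized Bergman measure, a probability measure.

\section{Canonical random metrics (Proofs of the main results)}

A geodesic starting at $H$ has the form $H_s=e^{-s\Lambda}$ in an $H$-orthonormal basis, with $\Lambda$ Hermitian. Along it $\cE_k$ is affine, and $\phi_s=\phi_{H_s}$ has nonnegative geodesic curvature $c=\ddot\phi_s-|\bar\partial\dot\phi_s|^2$. Hence $\cE(\phi_s)$ and $\cE_\theta(\phi_s)$ are convex, and by \cite{Bo}
\begin{equation}\label{hess}
\frac{d^2}{ds^2}\cE(\phi_s)=\int c\,\MA(\phi_s),\qquad\frac{d^2}{ds^2}\cL_k(\phi_s)\ge\int c\,\beta_k(\phi_s).
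\end{equation}
So $\cD_k$ is geodesically convex.

For $\psi\in\cH$ let $G_\psi$ be the product $\int\|s\|^2e^{-k\psi}\MA(\psi)$, and write $F_{G_\psi}=b_\psi e^{k\psi}$. The Bergman kernel expansion \cite[Thm.~4.1.1 and 4.1.2]{MM} gives
\begin{equation}\label{tyz}
b_\psi=1+\frac{R_\psi-\bar R}{2k}+O(k^{-2}),\qquad\frac{\beta_k(\psi)}{\MA(\psi)}=1-\frac{R_\psi-\bar R}{2k}+O(k^{-2}).
\end{equation}
These expansions continue to all orders, with coefficients that are differential operators in $\psi$. They hold in $C^\infty$, uniformly when $\psi$ and the metric on an auxiliary bundle range over compact sets. In particular $\phi_{G_\psi}=\psi+O(k^{-2})$. Absorbing $b_\psi$ into the metric on $K_X$, we also get a complete expansion of the measure
\begin{equation}\label{sigma}
\sigma_k(\psi):=k\big(\beta_k(\phi_{G_\psi})-b_\psi\MA(\psi)\big)=\big(\bar R-R_\psi+O(1/k)\big)\MA(\psi),
\end{equation}
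which has total mass zero.

Consider a geodesic starting at $G_\psi$, and let the orthonormal basis $(s_j)$ diagonalize $\Lambda$, with eigenvalues $\lambda_j$. At $s=0$ we have $\dot\phi=(kNb_\psi)^{-1}\sum\lambda_j\|s_j\|^2e^{-k\psi}$. Therefore
\begin{equation}\label{grad}
\dot\cE_k=\int\dot\phi\,b_\psi\MA(\psi),\qquad\dot\cD_k=\int\dot\phi\,\sigma_k(\psi),\qquad\int|\dot\phi|\MA(\psi)\le\frac2{kN}\sum|\lambda_j| .
\end{equation}

The next lemma collects consequences which are essentially known \cite{D2,Bo,BBGZ,B}. Part (iii) is the determinantal Moser--Trudinger inequality of \cite{B}.

\begin{lem}\label{lem:known}
\begin{enumerate}
\item[(i)] For $\psi\in\cH$, $J_k(G_\psi)$ is bounded, $\cE_k(G_\psi)\to\cE(\psi)$ and $\cD_k(G_\psi)\to\cM(\psi)$.
\item[(ii)] For all $H$, we have $J_k(H)=\sup\phi_H-\cE_k(H)+O(k^{-1}\log k)$ and $\cE(\phi_H)\ge\cE_k(H)-C(1+J_k(H))/k$.
\item[(iii)] For all $\phi\in\cH$, $\cL_k(\phi)\ge\cE(\phi)-CJ(\phi)/k$.
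\end{enumerate}
\end{lem}

\begin{proof}
(i) The first claim follows from $e^{-Ck}\le G_\psi\le e^{Ck}$. The differential of $\psi\mapsto\cE_k(G_\psi)$ is $(b_\psi-k^{-1}\Delta_\psi b_\psi)\MA(\psi)$. Integrating \eqref{tyz} along $t\psi$ gives $\cE_k(G_\psi)\to\cE(\psi)$ and $k(\cL_k(\psi)-\cE_k(G_\psi))\to\cM(\psi)$. Finally, $\cL_k(\phi_{G_\psi})=\cL_k(\psi)+O(k^{-2})$.

(ii) We may take $H$ normalized. Then $F_H\le b_0\le2$ and $\int F_H\,\mu=\tr H^{-1}/N\ge1/N$, which gives the first claim. The function $\cE(\phi_{H^s})$ is convex in $s$. At $s=0$ it is $O(k^{-2})$, and its derivative there is at least $-(1+C/k)J_k(H)$ by \eqref{tyz} and \eqref{grad}.

(iii) Let $\sup\phi=0$, and let $\phi_s$ be the weak geodesic from $0$ to $\phi$. Along it $\cL_k$ is convex \cite{Bo} and $\cE$ is affine. Since $\dot\phi_0\le0$,
\[
\cL_k(\phi)\ge\int\dot\phi_0\,\beta_k(0)\ge(1+C/k)\int\dot\phi_0\,\mu=(1+C/k)\cE(\phi).\qedhere
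\]
\end{proof}

We will also use Theorem \ref{thm:action} below. Its proof depends on nothing else in this section.

\subsection{Wishart laws}

For $H,G\in\cB_k$ put
\[
W(H,G):=\log\Big(\frac1N\tr(H^{-1}G)\Big)-\frac1N\log\det(H^{-1}G)\ge0 .
\]
The integral $c_N(\gamma):=\int e^{-\gamma W(H,G)}dH$ is independent of $G$. Take $G$ to be the identity and represent $H$ by $P=H^{-1}$ with $\tr P=N$. Then $e^{-\gamma W}dH$ is a constant times $(\det P)^{\gamma/N-N}dP$. By the classical Wishart integral, $c_N(\gamma)$ is finite if and only if $\gamma>N(N-1)$, and then
\begin{equation}\label{cN}
c_N(\gamma)=a_N\frac{N^\gamma}{\Gamma(\gamma)}\prod_{j=0}^{N-1}\Gamma\Big(\frac\gamma N-j\Big).
\end{equation}
Here $a_N$ depends only on the normalization of $dH$. We call $e^{-\gamma W(H,G)}dH/c_N(\gamma)$ the \emph{Wishart law centered at $G$}.

The mean of $W$ under this law is $-(\log c_N)'(\gamma)$. For $x\ge1$ we have $\log x-1\le\Gamma'(x)/\Gamma(x)\le\log x$. So for $\gamma\ge N^2$ the mean is at most $1+N^{-1}\log(N^N/N!)$. It follows that
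\begin{equation}\label{meanW}
\E\,W\le2\quad\text{and}\quad c_N(N^2)\le e^{2\gamma}c_N(\gamma)\qquad(\gamma\ge N^2).
\end{equation}

If $H$ and $G$ are scaled so that $\tr(H^{-1}G)=N$, then $G\le NH$, and hence
\begin{equation}\label{scaled}
\phi_H\le\phi_G+\frac{\log N}k,\qquad\cE_k(H)=\cE_k(G)-\frac{W(H,G)}k .
\end{equation}

\begin{lem}\label{lem:W}
\begin{enumerate}
\item[(i)] $\cD_k(H)\le\cD_k(G)+W(H,G)+\log N$. If $G=G_\psi$, the term $\log N$ may be replaced by $C_\psi/k$.
\item[(ii)] Suppose that $J_k(G_k)$ is bounded, that $\phi_{G_k}\to\phi\in\cX$ in $L^1$, and that $\cE_k(G_k)\to\cE(\phi)$. If $W(H_k,G_k)=o(k)$, then $\phi_{H_k}\to\phi$ in $\cX$.
\end{enumerate}
\end{lem}

\begin{proof}
Scale $H$ as in \eqref{scaled}. The first claim of (i) follows because $\cL_k$ is increasing. If $G=G_\psi$, the concavity of $\cL_k$ and Jensen's inequality give
\[
k\big(\cL_k(\phi_H)-\cL_k(\phi_G)\big)\le\log\int\frac{F_H}{F_G}\beta_k(\phi_G)\le\frac{C_\psi}k+\log\int F_He^{-k\psi}\MA(\psi).
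\]
The last integral is $\tr(H^{-1}G)/N=1$.

In (ii) we have $J_k(H_k)\le J_k(G_k)+o(1)$. So Lemma \ref{lem:known}(ii) gives $\liminf\cE(\phi_{H_k})\ge\cE(\phi)$. Together with \eqref{scaled}, this shows that $(\phi_{H_k})$ is precompact in $L^1$ and that every limit point $\phi'$ satisfies $\phi'\le\phi$ and $\cE(\phi')\ge\cE(\phi)$. By (P2), $\phi'=\phi$. The energies then converge by upper semicontinuity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit} (critical coupling)}

Lemma \ref{lem:W}(i) bounds $e^{-\gamma\cD_k}$ from below by a single Wishart density. The key point is that a mixture of them bounds it from above, with no loss in the coefficient of $W$.

\begin{prop}\label{prop:dom}
Let $(X,L)$ be any polarized manifold. There is a constant $C$ with the following property. For large $k$ and all $\gamma\ge N(N-1)$ there is a measure $\rho$ on $\cB_k$, of mass at most one, such that for all $H$
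\[
e^{-\gamma\cD_k(H)}\le\int e^{-\gamma\left(W(H,G)+\tilde\cD_k(G)\right)}\rho(dG),\qquad\tilde\cD_k:=\cD_k-\frac C{\sqrt N}\big(1+J_k+|\cD_k|\big).
\]
\end{prop}

\subsubsection{Describing a Bergman metric with small entropy}

The space $\cB_k$ has dimension $N^2-1$. However, $F_G$ is well approximated by a few Gaussian sections, and we now show that each of them costs an entropy of order $N$ only. Let $(s_j)$ be $G$-orthonormal. A \emph{$G$-Gaussian section} is $N^{-1/2}\sum g_js_j$, where the $g_j$ are independent standard complex Gaussians. Its variance at $x$ is $F_G(x)$. We write $\Ent$ for relative entropy.

\begin{lem}\label{lem:code}
For each $r\ge1$ there is a probability measure $\Pi$ on $H^0(X,kL)^r$ with the following property. If $G$ is normalized and $Q_G$ is the law of $r$ independent $G$-Gaussian sections, then
\[
\Ent(Q_G|\Pi)\le3rN\big(1+\cD_k^0(G)\big)+CN\big(\log k+J_k(G)\big).
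\]
\end{lem}

\begin{proof}
We extend both laws by auxiliary variables $y\in X^N$ and $\tau\in\mathbb Z^N$. This can only increase the relative entropy.

Under $\Pi$, let $y$ have law $\mu^{\otimes N}$, and let the $\tau_j$ be independent of $y$ and of each other, with weights proportional to $(1+|\tau_j|)^{-2}$. For almost all $y$, evaluation at $y_1,\dots,y_N$ is an isomorphism on $H^0(X,kL)$. Given $(y,\tau)$, choose the $r$ sections so that all their values at the points $y_j$ are independent centered complex Gaussians, with variances $e^{\tau_j}$.

Next let $K(y)$ be the covariance matrix of the values of a $G$-Gaussian section at $y_1,\dots,y_N$. Put
\[
\kappa(y):=\frac{\det K(y)}{\prod_jF_G(y_j)}=\frac{\|\det(s_i(y_j))\|^2}{N^N\prod_jF_G(y_j)} .
\]
Hadamard's inequality gives $0\le\kappa\le1$. By Heine's formula,
\[
\bar\kappa:=\int\kappa\,\mu^{\otimes N}=\frac{N!}{N^N}e^{-N\cD_k^0(G)}\ge e^{-N(1+\cD_k^0(G))}.
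\]
Under $Q_G$, let $y$ be independent of the sections, with law $\kappa\,\mu^{\otimes N}/\bar\kappa$, and let $\tau_j=\lceil\log F_G(y_j)\rceil$.

The chain rule splits the relative entropy into three terms. The term coming from $y$ is at most $-\log\bar\kappa$, since $\kappa\le1$.

The eigenvalues of $G$ lie in $[1,e^{kNJ_k(G)}]$, so $|\tau_j|\le kNJ_k(G)+2$. Hence the term coming from $\tau$ is at most $CN(\log k+J_k(G))$.

Given $(y,\tau)$, let $D$ be the diagonal matrix with entries $e^{\tau_j}$. Each section contributes
\[
\tr(D^{-1}K)-N-\log\det(D^{-1}K)\le N-\log\kappa(y),
\]
because $F_G(y_j)\le e^{\tau_j}\le eF_G(y_j)$. Finally, $\E(-\log\kappa)\le\log\E(1/\kappa)\le-\log\bar\kappa$. Adding the three terms proves the lemma.
\end{proof}

\subsubsection{The proof of Proposition \ref{prop:dom}}

\emph{Step one: representation by determinantal processes.}
Let $p=\lceil\gamma/N'\rceil$ and $M=pN'$. Let $\mathbb P$ be the law of a pair $(x,t)$, where $x\in X^M$ consists of $p$ independent copies of the adjoint determinantal process, and $t$ is independent and uniform on the simplex $\{t_i>0,\ \sum_{i=1}^M t_i=1\}$. For a positive continuous function $w$ put
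\[
\langle w\rangle:=\sum_it_iw(x_i),\qquad q_w(x,t):=\langle w\rangle^{-M}\big(\det T_k'[1/w]\big)^{-p}.
\]
By Feynman's formula, the mean of $\langle w\rangle^{-M}$ over the simplex is $\prod_iw(x_i)^{-1}$. So \eqref{heine} gives
\begin{equation}\label{qw}
\int q_w\,d\mathbb P=1 .
\end{equation}
Note that $q_w$ is unchanged when $w$ is multiplied by a constant.

Let $G=G(x,t)$ be the Hermitian form $\sum_it_i\|s(x_i)\|^2$ on $H^0(X,kL)$. It is almost surely positive definite, since $M\ge N$. We have $\langle F_H\rangle=\tr(H^{-1}G)/N$. Hence \eqref{qw} for $w=F_H$ may be written
\begin{equation}\label{rep}
e^{-M\cD_k(H)}=\int e^{-MW(H,G)}(\det G)^{-M/N}d\mathbb P .
\end{equation}
Moreover $\langle F_G\rangle=1$, so that $(\det G)^{-M/N}=e^{-M\cD_k(G)}q_{F_G}(x,t)$. Multiply \eqref{rep} by $e^{(M-\gamma)\cD_k(H)}$ and apply Lemma \ref{lem:W}(i) under the integral sign. Since $0\le M-\gamma\le N'$, we get
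\begin{equation}\label{rep2}
e^{-\gamma\cD_k(H)}\le N^{N'}\int e^{-\gamma(W(H,G)+\cD_k(G))}\,q_{F_G}(x,t)\,d\mathbb P .
\end{equation}

\emph{Step two: domination by a probability density.}
We cannot apply \eqref{qw} to $q_{F_G}$, because $G$ depends on $(x,t)$. Take $r=\lceil\sqrt N\rceil$ in Lemma \ref{lem:code}. To $r$ sections $\zeta_a$ attach the function $w=r^{-1}\sum\|\zeta_a\|^2$, and set $q_w=0$ if $w$ has a zero. Then $\bar q:=\int q_w\,d\Pi$ satisfies $\int\bar q\,d\mathbb P\le1$.

Fix $(x,t)$ and rescale $G(x,t)$ so that it is normalized. Let $\E_G$ denote expectation under $Q_G$. Since $r>n$, almost surely $w>0$. At each point $rw/F_G$ is a Gamma variable of parameter $r$, so
\[
\E_Gw=F_G,\qquad\E_G\frac1w=\frac r{r-1}\,\frac1{F_G}.
\]
Both $\log$ and $\log\det$ are concave. Therefore
\[
\E_G\log\langle w\rangle\le\log\langle F_G\rangle,\qquad\E_G\log\det T_k'[1/w]\le\log\det T_k'[1/F_G]+\frac{N'}{r-1}.
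\]
The Gibbs variational inequality now gives
\[
\log\bar q(x,t)\ge\E_G\log q_w(x,t)-\Ent(Q_G|\Pi)\ge\log q_{F_G}(x,t)-\frac M{r-1}-\Ent(Q_G|\Pi).
\]
We insert Lemma \ref{lem:code} and the bound $\cD_k^0\le\cD_k+C(1+J_k)$ of Theorem \ref{thm:action}(a). Since $\gamma\ge N^2/2$, the result is
\[
N^{N'}q_{F_G}\le\bar q\,\exp\Big(\frac{C\gamma}{\sqrt N}\big(1+J_k(G)+|\cD_k(G)|\big)\Big).
\]
By \eqref{rep2}, the proposition holds with $\rho$ the image of $\bar q\,\mathbb P$ under $(x,t)\mapsto G$. \qed

\subsubsection{End of proof of Theorem \ref{thm:crit}}

By Lemma \ref{lem:W}(i), with any fixed $G$, $Z_k(\gamma)$ is at least a positive multiple of $c_N(\gamma)$. This is infinite for $\gamma\le N(N-1)$. Under $(\star)$, (P5) and Theorem \ref{thm:action}(c) give $\tilde\cD_k\ge-C$ for large $k$. Proposition \ref{prop:dom} then yields $Z_k(\gamma)\le e^{C\gamma}c_N(\gamma)<\infty$ for $\gamma>N(N-1)$. \qed

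\subsection{Proof of Theorem \ref{thm:ldp} (LDP)}

Write $\gamma=\gamma_k$. Let $\Gamma_k$ be the image on $\cX$ of the measure $e^{-\gamma\cD_k}dH/c_N(\gamma)$. The following proposition makes no stability assumption.

\begin{prop}\label{prop:ldp}
Let $(X,L)$ be any polarized manifold and assume $\liminf\gamma_k/N_k^2>1$. For every open set $U\subset\cX$,
\[
\liminf\gamma^{-1}\log\Gamma_k(U)\ge-\inf_U\cM .
\]
If $\cF\subset\cX$ is closed, and either $\cM$ is coercive or $J$ is bounded on $\cF$, then
\[
\limsup\gamma^{-1}\log\Gamma_k(\cF)\le-\inf_\cF\cM .
\]
\end{prop}

\begin{proof}
\emph{The lower bound.} Let $\psi\in U\cap\cH$. By Lemmas \ref{lem:known}(i) and \ref{lem:W}(i), the measure $e^{-\gamma\cD_k}dH/c_N(\gamma)$ dominates $e^{-\gamma(\cM(\psi)+o(1))}$ times the Wishart law centered at $G_\psi$. By \eqref{meanW}, that law gives mass at least $1/2$ to $\{W(H,G_\psi)\le4\}$. For large $k$ this set is mapped into $U$, by Lemma \ref{lem:W}(ii). The bound follows, since $\inf_{U\cap\cH}\cM=\inf_U\cM$ by (P4).

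\emph{An a priori estimate.} We claim that if $\phi_H\in\cF$, then for all $G$, writing $W=W(H,G)$,
\begin{equation}\label{apriori}
J_k(G)\le C\big(1+|\cD_k(G)|+W/k\big),\qquad\cD_k(G)\ge-C(1+W/k).
\end{equation}
If $\cM$ is coercive this follows from Theorem \ref{thm:action}(c).

Suppose instead that $J$ is bounded on $\cF$. Scale so that $\sup\phi_H=0$ and \eqref{scaled} holds, and put $\eta=(W+|\cD_k(G)|)/k$. We have $\cE_k(H)\le k^{-1}\log\int F_H\,\mu\le0$, and so
\[
\cL_k(\phi_G)=\cE_k(H)+\frac{W+\cD_k(G)}k\le\eta .
\]
Since $\phi_G+1\ge\phi_H$, (P2) gives $d:=d_1(\phi_G+1,\phi_H)=\cE(\phi_G)+1-\cE(\phi_H)$. As $d_1(\phi_H,0)=J(\phi_H)\le C$, both $\sup\phi_G$ and $J(\phi_G)$ are at most $C(1+d)$. Lemma \ref{lem:known}(iii) then gives $\cL_k(\phi_G)\ge d/2-C$. Thus $d\le C(1+\eta)$, and by Lemma \ref{lem:known}(ii)
\[
J_k(G)=\sup\phi_G-\cL_k(\phi_G)+\cD_k(G)/k+o(1)\le C(1+\eta).
\]
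Together with the bound $\cD_k\ge-C(1+J_k)$ from Theorem \ref{thm:action}(a), this proves \eqref{apriori}.

\emph{The upper bound.} Integrate Proposition \ref{prop:dom} over $\{\phi_H\in\cF\}$, and split the pairs $(H,G)$ according to the size of $W$.

By \eqref{apriori}, $\tilde\cD_k(G)\ge-C(1+W/k)$. So, by \eqref{meanW}, the pairs with $W>\sqrt k$ contribute to $\Gamma_k(\cF)$ at most
\[
\exp\Big(C\gamma-\big((1-C/k)\gamma-N^2\big)\sqrt k\Big)\frac{c_N(N^2)}{c_N(\gamma)}\le e^{-\delta\gamma\sqrt k}.
\]

Now fix $A<\inf_\cF\cM$. It suffices to show that, for large $k$, all pairs with $W\le\sqrt k$ satisfy $\tilde\cD_k(G)\ge A$, since they then contribute at most $e^{-\gamma A}$. Suppose that this fails for pairs $(H_k,G_k)$ along a subsequence. By \eqref{apriori}, $\cD_k(G_k)$ and $J_k(G_k)$ are bounded, and hence $\limsup\cD_k(G_k)\le A$. Theorem \ref{thm:action}(b) gives a further subsequence along which $\phi_{G_k}\to\phi$, with $\cM(\phi)\le A$. Lemma \ref{lem:W}(ii) applies to it and shows that $\phi_{H_k}\to\phi$. So $\phi\in\cF$, which contradicts the choice of $A$.
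\end{proof}

Under $(\star)$ the K-energy is coercive, and its sublevel sets are compact by (P4). Taking $U=\cF=\cX$ gives the asymptotics of $Z_k$. Dividing by $\Gamma_k(\cX)$ gives the LDP. \qed

\subsection{Proof of Theorem \ref{thm:equiv}}

Under (1) the rate function is good and vanishes only at the cscK metric, which gives (2). Since $J$ is continuous on $\cX$, (2) implies (3).

Assume (3). Apply Proposition \ref{prop:ldp} with $\cF=\{J\le A\}$ and $U=\cX$. It gives $\inf_\cF\cM\le\inf_\cX\cM$. By (P4), $\cM$ attains its minimum on $\cX$, and by (P5) the minimizer is a cscK metric.

Next fix a large $k$ with $Z_k(\gamma_k)<\infty$. The group $\Aut(X,kL)$ is an algebraic subgroup of $PGL(N,\mathbb C)$, and it preserves the canonical probability measure on $\cB_k$. A compact set of probability greater than $1/2$ therefore meets all its translates. Since $PGL(N,\mathbb C)$ acts properly on $\cB_k$, the group is compact. A compact complex linear algebraic group is finite, so $\Aut(X,L)\subset\Aut(X,kL)$ is finite. \qed

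\subsection{Proof of Theorem \ref{thm:szego} (strong Szeg\"o type theorem)}

Put $\ell(H)=\int\phi_H\,u\,\mu_*$ and $B=k^{2n+2}$. We use normal coordinates $\Lambda$ on $\cB_k$, with $\tr\Lambda=0$, and the Hilbert--Schmidt norm $|\Lambda|$.

In such coordinates the increment of $\log F_H(x)$ is $\log\langle e^\Lambda v,v\rangle$, for a unit vector $v$ depending on $x$. It is bounded by $|\Lambda|$. For $|\Lambda|\le1$ its derivatives of orders one to three are bounded by absolute constants. Hence these derivatives are bounded by $C$ for $\ell$. By \eqref{heine} they are bounded by $CN^2\le B$ for $\cD_k$.

\emph{Step one: approximate critical points.}
We argue as in \cite{D1}. The map $\psi\mapsto(\bar R-R_\psi)\MA(\psi)/\mu_*$ has linearization $\mathbb L$ at $\psi_*$. By the implicit function theorem, for small $\epsilon$ it takes the value $\epsilon u$ at a smooth potential
\[
\psi_\epsilon=\psi_*+\epsilon\,\mathbb L^{-1}u+O(\epsilon^2).
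\]
The linearization at $\psi_\epsilon$ is still invertible on functions of mean zero, and every term in the expansion \eqref{sigma} has mass zero. So, given any $r$, we can solve successively for smooth functions $\eta_{j,\epsilon}$, depending smoothly on $\epsilon$, such that
\[
\psi_{k,\epsilon}:=\psi_\epsilon+\sum_{1\le j<r}k^{-j}\eta_{j,\epsilon}\qquad\text{satisfies}\qquad\sigma_k(\psi_{k,\epsilon})=\big(\epsilon u+O(k^{-r})\big)\mu_* .
\]
Write $G^\epsilon=G_{\psi_{k,\epsilon}}$. By \eqref{grad}, the differential of $\cD_k-\epsilon\ell$ at $G^\epsilon$ is $O(k^{-r})$. We take $r$ so large that $k^{-r}\le B^{-20}$.

\emph{Step two: the minimizer.}
Consider a geodesic starting at $G^0$. In \eqref{hess}, $kc$ is a fixed multiple of $|\xi_\Lambda^\perp|^2$. Here $\xi_\Lambda^\perp$ is the component normal to $X$ of the vector field which $\Lambda$ induces on projective space. We use the estimate
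\[
|\Lambda|^2\le Ck^2\int_X|\xi_\Lambda^\perp|^2\,\omega_{FS}^n
\]
of Phong and Sturm \cite[Thm.~2]{PS}. It holds when $\Aut(X,L)$ is finite, the embeddings have bounded geometry in the sense of \cite{D1}, and their moment matrices are close to scalars in operator norm. The last two conditions follow from \eqref{tyz}. Since $\beta_k(\phi_{G^0})\ge\MA(\phi_{G^0})/2$, the Hessian of $\cD_k$ at $G^0$ is at least $k^{-n-2}/C\ge4/B$.

In normal coordinates at $G^0$ the Hessian is therefore at least $2/B$ for $|\Lambda|\le B^{-2}$. So $\cD_k$ has a nondegenerate critical point $H_k$ at distance $O(Bk^{-r})$ from $G^0$. By convexity it is the unique minimizer, and in particular it does not depend on $r$.

By Cauchy's estimates, the $j$th covariant derivatives of a $G^0$-unit section are $O(k^{(n+j)/2})$, in the metric defined by $\psi_{k,0}$. Hence, within distance one of $G^0$,
\begin{equation}\label{Cj}
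\|\phi_H-\phi_{G^0}\|_{C^j(X)/\mathbb R}\le C_jk^{C_j}\operatorname{dist}(H,G^0).
\end{equation}
Since $r$ is arbitrary, $\phi_{H_k}\to\psi_*$ smoothly.

From now on we use normal coordinates at $H_k$. For $|\Lambda|\le1$ we have
\[
\cD_k-\cD_k(H_k)=\tfrac12\langle Q\Lambda,\Lambda\rangle+O(B|\Lambda|^3),\qquad\ell-\ell(H_k)=\langle l,\Lambda\rangle+O(|\Lambda|^2),
\]
where $1/B\le Q\le B$ and $|l|\le C$.

\emph{Step three: Laplace's method.}
By hypothesis $\gamma\ge B^{20}$. Put $\varrho=\gamma^{-2/5}$. The Haar density in normal coordinates is
\[
\prod_{i<j}\Big(\frac{\sinh((\lambda_i-\lambda_j)/2)}{(\lambda_i-\lambda_j)/2}\Big)^2\in\big[1,e^{N^2|\Lambda|}\big].
\]
So on $\{|\Lambda|\le\varrho\}$ the measure $\exp\big(\sqrt\gamma(\ell-\ell(H_k))-\gamma(\cD_k-\cD_k(H_k))\big)dH$ equals
\[
(1+o(1))\exp\Big(\sqrt\gamma\langle l,\Lambda\rangle-\frac\gamma2\langle Q\Lambda,\Lambda\rangle\Big)d\Lambda .
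\]
For $|\Lambda|\ge\varrho$, convexity along rays gives $\cD_k-\cD_k(H_k)\ge\varrho|\Lambda|/(4B)$, and the quadratic form obeys the same bound. There both densities are at most $\exp(-\gamma^{3/5}|\Lambda|/(8B))$. So this region has mass at most $\exp(-\gamma^{1/5}/(16B))$ for both measures. That is negligible, because the Gaussian integral is at least $(\gamma B)^{-N^2}$. Dividing by the same integral with $\ell=0$, we get
\[
\log\E\,e^{\sqrt\gamma(\ell-\ell(H_k))}=\tfrac12\langle Q^{-1}l,l\rangle+o(1).
\]
We also see that $|\Lambda|\le\varrho$ with probability tending to one. By \eqref{Cj} this proves the last claim of the theorem.

\emph{Step four: the variance.}
Take $\epsilon=B^{-10}$. The distance from $G^\epsilon$ to $G^0$ is $O(k\sqrt N\epsilon)$, so the coordinate $\Lambda$ of $G^\epsilon$ is $O(B\epsilon)$. By Step one, $Q\Lambda=\epsilon l+O(B^3\epsilon^2)$. Hence
\[
\ell(G^\epsilon)-\ell(G^0)=\epsilon\langle Q^{-1}l,l\rangle+O(B^4\epsilon^2).
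\]
On the other hand, $\phi_{G^\epsilon}$ is, up to $O(k^{-r})$, a polynomial in $1/k$. Its constant term is $\psi_\epsilon$ and its coefficients are smooth in $\epsilon$. So the left side equals $\epsilon\big(\int u\,\mathbb L^{-1}u\,\mu_*+o(1)\big)$. Thus $\langle Q^{-1}l,l\rangle\to\int u\,\mathbb L^{-1}u\,\mu_*$, which proves the theorem. The corollary follows, since convergence of Laplace transforms implies convergence in law. \qed

\subsection{A brief account of the $\nu$-balancing energy}\label{sub:nu}

Let $\nu$ be a smooth volume form of mass one. Up to normalization, the action studied in \cite{KZ} is $S_k(H)=k\big(\int\phi_H\,\nu-\cE_k(H)\big)$. It is larger than $\cD_k$ by a factor of order $k$, and Proposition \ref{prop:dom} is not needed.

\begin{prop}
Let $(X,L)$ be any polarized manifold and let $\gamma_k\ge N_k^2$. For this action the measures \eqref{gibbs} satisfy an LDP on the space of $\omega$-psh functions with supremum zero, with its $L^1$-topology. The speed is $k\gamma_k$, and the rate function is $\int\phi\,\nu-\cE(\phi)$ minus its infimum.
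\end{prop}

\begin{proof}
For $\psi\in\cH$ we have $W(H,G_\psi)=\log\int e^{k(\phi_H-\psi)}\MA(\psi)+k(\cE_k(G_\psi)-\cE_k(H))$. Combining this with \eqref{scaled} gives, uniformly in $H$,
\[
\int\phi_H\,\nu-\sup(\phi_H-\psi)-\cE(\psi)-o(1)\le\frac{S_k(H)-W(H,G_\psi)}k\le\int\psi\,\nu-\cE(\psi)+o(1).
\]
Consider the measures $e^{-\gamma S_k}dH/c_N(\gamma)$. The right inequality gives the lower bound as in Proposition \ref{prop:ldp}, using (P1) to pass from $\cH$ to general $\phi$.

Given $\phi$ and $\epsilon>0$, choose $\psi\ge\phi$ in $\cH$. By Hartogs' lemma the left side is at least $\int\phi\,\nu-\cE(\psi)-\epsilon$ when $\phi_H$ lies in a small neighbourhood of $\phi$ and $k$ is large. Letting $\psi$ decrease to $\phi$ gives the local upper bound. This suffices, since the space is compact.
\end{proof}

\section{Asymptotics for the action, uniformly on the Bergman space}\label{sec:action}

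It remains to prove the following result. Part (c) is a determinantal Moser--Trudinger inequality with a coercive gain.

\begin{thm}\label{thm:action}
Let $(X,L)$ be any polarized manifold.
\begin{enumerate}
\item[(a)] On $\cB_k$ we have $0\le\cD_k^0\le\cD_k+C(1+J_k)$.
\item[(b)] Let $G_k$ be normalized products, given for infinitely many $k$, with $J_k(G_k)$ and $\cD_k(G_k)$ bounded above. Then, along a subsequence, $\phi_{G_k}$ converges strongly to some $\phi\in\cX$, $\cE_k(G_k)\to\cE(\phi)$, and $\liminf\cD_k(G_k)\ge\cM(\phi)$.
\item[(c)] If $\cM$ is coercive, then $\cD_k\ge\delta J_k-C$ on $\cB_k$.
\end{enumerate}
\end{thm}

\subsection{Comparison of Toeplitz determinants}

\begin{lem}\label{lem:comp}
For every continuous function $w\ge1$,
\[
\log\det T_k'[w]\le(1+C/k)\log\det T_k[w]+CN .
\]
\end{lem}

\begin{proof}
We first pass from $kL+K_X$ to $(k+m)L$. Give $K_X$ the metric induced by $\mu$. Give $H^0(X,mL-K_X)$ a Hermitian norm which dominates the sup norm. This bundle has no base points, so the mean of $\log\|a(x)\|^2$ over unit sections $a$ is at least $-C$, uniformly in $x$. Hence some unit section satisfies $\int\log\|a\|^2\,\beta\ge-C$, where $\beta=\beta_k(-k^{-1}\log w)$. By \eqref{heine} and Jensen's inequality,
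\[
\log\det T_k'[w]\le\log\det T_k'[w\|a\|^2]+CN' .
\]
The quotient $\det T_k'[w\|a\|^2]/\det T_k'[\|a\|^2]$ is the determinant of the compression of $T_{k+m}[w]$ to the subspace $a\cdot H^0(X,kL+K_X)$. Since $T_{k+m}[w]\ge1$, it is at most $\det T_{k+m}[w]$, by interlacing of eigenvalues. Also $T_k'[\|a\|^2]\le1$. Thus
\[
\log\det T_k'[w]\le\log\det T_{k+m}[w]+CN .
\]

Next we pass from $(k+m)L$ to $kL$. Let $M_j$ be multiplication by $e_j$, acting on $H^0(X,kL)$. Since $\sum\|e_j\|^2=1$,
\[
\sum M_j^*M_j=1,\qquad\sum M_j^*T_{k+m}[w]M_j=T_k[w].
\]
For $f\in H^0(X,(k+m)L)$, $M_j^*f$ is the Bergman projection of the smooth section $\langle f,e_j\rangle$ of $kL$. The $\bar\partial$ of this section is pointwise at most $C\|f\|$. H\"ormander's estimate therefore gives $\sum\|M_j^*f\|_{L^2}^2\ge(1-C/k)\|f\|_{L^2}^2$, that is, $\sum M_jM_j^*\ge1-C/k$. By the operator Jensen inequality for the logarithm, and since $\log T_{k+m}[w]\ge0$,
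\[
\tr\log T_k[w]\ge\tr\Big(\sum M_jM_j^*\log T_{k+m}[w]\Big)\ge(1-C/k)\tr\log T_{k+m}[w].\qedhere
\]
\end{proof}

To prove (a), take $H$ normalized and apply the lemma to $w=2/F_H\ge1$. Since $\cD_k^0\ge0$, we have
\[
0\le\frac1N\log\det T_k[w]\le\log2+kJ_k(H).
\]
Moreover $N/N'=1+O(1/k)$. Hence
\[
\frac1{N'}\log\det T'_k[w]\le\frac1N\log\det T_k[w]+C(1+J_k(H)),
\]
which is (a).

\subsection{Compactness}

Let $G_k$ be as in (b), and write $\phi_k=\phi_{G_k}$. By Lemma \ref{lem:known}(ii), $\sup\phi_k\to0$. So we may assume that $\phi_k\to\phi$ in $L^1$, with $\sup\phi=0$. The same lemma and (P1) give
\begin{equation}\label{usc}
\cE_k(G_k)\le\cE(\phi_k)+o(1),\qquad\limsup\cE(\phi_k)\le\cE(\phi).
\end{equation}
Since $\cE_k(G_k)=-J_k(G_k)$ is bounded, $\phi\in\cX$.

Fix $\psi\in\cH$ and consider the convex function
\[
f(a)=\frac1N\log\det\Big(G_k^{-1}T_k\big[e^{a(\psi-\phi_k)}/F_{G_k}\big]\Big).
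\]
By (a), $f(0)=-\cD_k^0(G_k)$ is bounded. The arithmetic-geometric mean inequality gives $f(a)\le\log\int e^{a(\psi-\phi_k)}\mu$. The operators $T_k[e^{-k\psi}]$ and $G_\psi$ agree up to a bounded factor, so Lemma \ref{lem:known}(i) gives
\[
f(-k)=k\big(\cE_k(G_k)-\cE(\psi)+o(1)\big).
\]
For $a>0$, convexity gives $(f(0)-f(-k))/k\le(f(a)-f(0))/a$. Letting $k\to\infty$ and using (P1), we obtain
\[
\cE(\psi)-\liminf\cE_k(G_k)\le\frac1a\Big(C+\log\int e^{a(\psi-\phi)}\mu\Big),
\]
with $C$ independent of $\psi$ and $a$. Let $\psi$ decrease to $\phi$, and then let $a\to\infty$. This gives $\liminf\cE_k(G_k)\ge\cE(\phi)$. By \eqref{usc}, both $\cE_k(G_k)$ and $\cE(\phi_k)$ tend to $\cE(\phi)$. In particular the convergence is strong.

\subsection{The lower bound by the K-energy}

For $t\ge1$ choose $v_t\in\cH$ with $I(\phi,v_t)\le t^{-2}$, and put $\theta=t\,\omega_{v_t}$. By (P3) and (P4),
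\begin{equation}\label{lin}
\cM\ge-C\big(1+I(\cdot,v_t)\big),
\end{equation}
with $C$ independent of $t$. So $\cM+\cJ_\theta$ is coercive for large $t$, by (P3). By (P5) there is $\psi=\psi_t\in\cH$ with $R_\psi-\bar R=\tr_\psi\theta-\bar\theta$.

The functional
\[
\Phi_k(G):=\cD_k(G)+\cE_\theta(\phi_G)-\bar\theta\,\cE_k(G)
\]
is geodesically convex. By \eqref{sigma}, \eqref{grad} and the equation for $\psi$, its derivative at $G_\psi$ has the form $\int\dot\phi\,g_k\MA(\psi)$, with $\sup|g_k|=O(1/k)$.

The logarithms of the eigenvalues of $G_\psi^{-1}G_k$ are at least $-Ck$, and their sum is at most $CkN$. So $\sum|\lambda_j|\le CkN$ for the geodesic from $G_\psi$ to $G_k$. By convexity and \eqref{grad},
\[
\Phi_k(G_k)\ge\Phi_k(G_\psi)-C_t/k .
\]
Let $k\to\infty$. By Lemma \ref{lem:known}(i), the convergence just proved, and (P3),
\begin{align*}
\liminf\cD_k(G_k)&\ge\cM(\psi_t)+\cJ_\theta(\psi_t)-\cJ_\theta(\phi)\\
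&\ge\cM(\psi_t)+\frac t{n+1}I(\psi_t,v_t)-\frac1t .
\end{align*}
The left side is finite and independent of $t$. So \eqref{lin} forces $I(\psi_t,v_t)\to0$ as $t\to\infty$. Hence $\psi_t\to\phi$ in $\cX$, and lower semicontinuity gives $\liminf\cD_k(G_k)\ge\cM(\phi)$. This proves (b).

\subsection{Coercivity}

If $\cM$ is coercive, choose $A>0$ such that $\cM\ge2$ on $\{J=A\}$. We claim that $\cD_k\ge1$ on $\{J_k=A\}$ for large $k$. Otherwise (b) would produce $\phi\in\cX$ with $J(\phi)=A$ and $\cM(\phi)\le1$.

For normalized $H$, the path $H^s$ is a geodesic starting at the identity, and $J_k(H^s)=sJ_k(H)$. At the identity, $\cD_k$ tends to $\cM(0)=0$. Convexity therefore gives
\[
\cD_k(H)\ge\frac{J_k(H)}{2A}-1\qquad\text{whenever }J_k(H)\ge A .
\]
On $\{J_k\le A\}$ the action is bounded below by (a). This proves (c). \qed

\begin{thebibliography}{99}

\bibitem{BRY} A. Barron, J. Rissanen, B. Yu, \emph{The minimum description length principle in coding and modeling}, IEEE Trans. Inform. Theory 44 (1998).

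\bibitem{B} R. J. Berman, \emph{Sharp asymptotics for Toeplitz determinants and convergence towards the Gaussian free field on Riemann surfaces}, Int. Math. Res. Not. (2012).

\bibitem{B2} R. J. Berman, \emph{Large deviations for Gibbs measures with singular Hamiltonians and emergence of K\"ahler--Einstein metrics}, Comm. Math. Phys. 354 (2017).

\bibitem{BBEGZ} R. J. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem{BBGZ} R. J. Berman, S. Boucksom, V. Guedj, A. Zeriahi, \emph{A variational approach to complex Monge--Amp\`ere equations}, Publ. Math. IH\'ES 117 (2013).

\bibitem{BDL1} R. J. Berman, T. Darvas, C. H. Lu, \emph{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. 21 (2017).

\bibitem{BDL2} R. J. Berman, T. Darvas, C. H. Lu, \emph{Regularity of weak minimizers of the K-energy and applications to properness and K-stability}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

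\bibitem{Bo} B. Berndtsson, \emph{Positivity of direct image bundles and convexity on the space of K\"ahler metrics}, J. Differential Geom. 81 (2009).

\bibitem{CC} X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (II): existence results}, J. Amer. Math. Soc. 34 (2021).

\bibitem{Da} T. Darvas, \emph{Geometric pluripotential theory on K\"ahler manifolds}, Contemp. Math. 735 (2019).

\bibitem{DK} J.-P. Demailly, J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 34 (2001).

\bibitem{D1} S. K. Donaldson, \emph{Scalar curvature and projective embeddings, I}, J. Differential Geom. 59 (2001).

\bibitem{D2} S. K. Donaldson, \emph{Scalar curvature and projective embeddings, II}, Q. J. Math. 56 (2005).

\bibitem{FKZ} F. Ferrari, S. Klevtsov, S. Zelditch, \emph{Random K\"ahler metrics}, Nuclear Phys. B 869 (2013); arXiv:1107.4575.

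\bibitem{FKZ2} F. Ferrari, S. Klevtsov, S. Zelditch, \emph{Simple matrix models for random Bergman metrics}, J. Stat. Mech. (2012).

\bibitem{F} J. Fine, \emph{Quantization and the Hessian of Mabuchi energy}, Duke Math. J. 161 (2012).

\bibitem{GZ} V. Guedj, A. Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem{Hi} T. Hisamoto, \emph{Metric entropy of K\"ahler potentials}, arXiv:2609.29002.

\bibitem{KZ} S. Klevtsov, S. Zelditch, \emph{Stability and integration over Bergman metrics}, J. High Energy Phys. (2014); arXiv:1404.0659.

\bibitem{LRV} H. Lacoin, R. Rhodes, V. Vargas, \emph{Path integral for quantum Mabuchi K-energy}, Duke Math. J. 171 (2022).

\bibitem{MM} X. Ma, G. Marinescu, \emph{Holomorphic Morse inequalities and Bergman kernels}, Progress in Mathematics 254, Birkh\"auser, 2007.

\bibitem{PS} D. H. Phong, J. Sturm, \emph{Scalar curvature, moment maps, and the Deligne pairing}, Amer. J. Math. 126 (2004).

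\end{thebibliography}

\end{document}
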